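\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cl}{Cl}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\theoremstyle{plain}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{conj}{Conjecture}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
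\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cyc}{\mathrm{cyc}}

\begin{document}
\title{Selmer groups, class groups and large $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the size of the Iwasawa modules that occur in arithmetic. Let $p$ be an odd prime. A Galois extension $F_\infty$ of a number field $F$ is \emph{admissible} if $G=\Gal(F_\infty/F)$ is a $p$-adic Lie group, only finitely many primes ramify, and $F_\infty$ contains the cyclotomic $\Zp$-extension $F^{\cyc}$. For an abelian variety $A/F$, let $X(A/F_\infty)$ be the Pontryagin dual of the $p^\infty$-Selmer group over $F_\infty$. For $v\mid p$, let $c_v$ be the height of the formal group of $A$ over a finite extension of $F_v$ where $A$ is semistable. We call $A$ \emph{ordinary} if $c_v=\dim A$ for all $v\mid p$.

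The following goes back to Mazur for $F^{\cyc}$, and to Harris \cite{Har} for $F(A[p^\infty])$; see also \cite{CH}.

\begin{conj} For every admissible extension, $X(A/F_\infty)$ has rank
\[ \sum_{v\mid p}[F_v:\Qp](c_v-\dim A) \]
over the Iwasawa algebra $\Zp G$. In particular it is torsion if $A$ is ordinary.
\end{conj}

The $\mathfrak{M}_H(G)$-conjecture \cite[Conjecture 5.1]{CFKSV} asks for more, namely torsion for a particular Ore set, in order to obtain a characteristic element. In his study of Euler characteristics and Akashi series, Wadsley \cite{Wad} suggests weakening that conjecture by enlarging the Ore set. Any such weakening still asserts that $X(A/F_\infty)$ is torsion.

The known results start from information over $F^{\cyc}$. If $G$ is pro-$p$ and $A$ has good ordinary reduction above $p$, it suffices that $X(A/F^{\cyc})$ be torsion with $\mu$-invariant zero \cite{CH}. The condition on $\mu$ may be dropped for uniform soluble $G$ \cite{HV,HO}. Torsion over $F^{\cyc}$ is known when the Selmer group over $F$ is finite, and for elliptic curves over $\Q$ when $F/\Q$ is abelian \cite{Kato}, but not in general. See \cite[\S4.2]{Lim} for a recent account.

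We prove the Conjecture, with no hypothesis on $A$, for all sufficiently large pro-$p$ extensions. For an integer $a>1$ put $F_a=F(\mu_{p^\infty},a^{1/p^\infty})$. Let $h$ be the stable Faltings height, and $h_{\min}(A)$ its least value on the abelian varieties joined to $A$ by an $F$-isogeny of $p$-power degree.

\begin{thmA} Let $A$ be any abelian variety over a number field $F$ containing $\mu_p$. There is an integer $a>1$ such that the following hold for every admissible pro-$p$ extension $F_\infty/F$ containing $F_a$.
\begin{enumerate}
\item The Conjecture is true for $X(A/F_\infty)$.
\item If $A$ is ordinary then
\[ \mu(X(A/F_\infty))=[F:\Q]\,\frac{h(A)-h_{\min}(A)}{\log p}. \]
\item If $A$ is ordinary then $X(A/F_\infty)$ is torsion for the Ore set $\cS_a^*=\bigcup_{n\geqslant0}p^n\cS_a$, where $\cS_a=\Zp G\smallsetminus\ker(\Zp G\rightarrow\Fp\Gal(F_a/F))$.
\end{enumerate}
\end{thmA}

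It follows that an arbitrary admissible extension satisfies the Conjecture once $\mu_p$ and the $p$-power roots of one suitable integer are adjoined. For example, every elliptic curve $E/\Q$ that is ordinary at $p$ has cotorsion Selmer group over $\Q(E[p^\infty],a^{1/p^\infty})$ for some $a$. Part (2) proves, for these extensions, the analogue of Greenberg's conjecture that each isogeny class has a member with $\mu=0$ \cite[Conjecture 1.11]{Gr1}. Part (3) is the $\mathfrak{M}_H(G)$-conjecture with $F_a$ in place of $F^{\cyc}$. When $G$ has no $p$-torsion, it gives $X(A/F_\infty)$ a characteristic element in $K_1((\Zp G)_{\cS_a^*})$ unconditionally.

Our second result concerns pseudo-null modules. Let $X_{\mathrm{nr}}(F_\infty)$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $F_\infty$. Greenberg \cite{Gr2} conjectured that it is pseudo-null when $F_\infty$ is the compositum of all $\Zp$-extensions of $F$. Hachimori and Sharifi \cite{HS} showed that pseudo-nullity fails for some admissible extensions of dimension greater than one, and asked whether it can always be achieved by enlarging the extension. Coates and Sujatha \cite[Conjecture B]{CS} predict pseudo-nullity for the dual fine Selmer group of an elliptic curve. The positive results we know of assume that some class group or Selmer group is small, or depend on computing cup products, as in \cite{Sh}.

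\begin{thmB} Let $F\neq\Q(\mu_3)$ be a number field containing $\mu_p$. Every finite set of primes of $F$ lies in a finite set $S$ with the following property. If $F_\infty/F$ is an admissible pro-$p$ extension that is unramified outside $S$ and contains the $p$-power roots of all $S$-units, then
\begin{enumerate}
\item $X_{\mathrm{nr}}(F_\infty)$ is a pseudo-null $\Zp G$-module;
\item so is the dual fine Selmer group over $F_\infty$ of every abelian variety $A/F$ that has good reduction outside $S$ and for which $F(A[p])/F$ is a $p$-extension.
\end{enumerate}
\end{thmB}

Thus the question of Hachimori and Sharifi has a positive answer for all admissible pro-$p$ extensions of such fields, and for every admissible extension after a finite change of base field. We do not assume Iwasawa's $\mu=0$ conjecture.

Both theorems rest on Theorem \ref{main}. It characterises the mod $p$ Galois representations with local conditions whose second Iwasawa cohomology becomes torsion in some tower. To prove it we show that, as long as the rank is positive, it can be lowered by adjoining the $p$-power roots of a prime $q$. The Chebotarev condition on $q$ is shown to be non-empty by a calculation in the skew field of fractions of a two-dimensional Iwasawa algebra. For Theorem B we run a second descent, on the multiplicity in codimension one.

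Several ideas are borrowed. Lemma \ref{kummer} is a form of Sharifi's description of Iwasawa modules over Kummer extensions by cup products \cite{Sh}. Trifkovi\'c \cite{Tri} used ramification in a non-split extension of characters to make $\mu$-invariants vanish. Lowering Selmer ranks with auxiliary primes is familiar from work such as \cite{MR}, and Ozaki \cite{Oz} used units to control class groups in ramified $p$-extensions. The specialisation argument in (\ref{main}) follows Monsky \cite{Mon}. The variation of $\mu$ under isogeny is due, over $F^{\cyc}$, to Schneider and Perrin-Riou \cite{Sch,PR}.

\section{Preliminaries}

\subsection{Notation}\label{notation}

For a compact $p$-adic Lie group $G$, the completed group algebras are $\Zp G$ and $\Fp G$; their basic properties are in \cite{AB1}. We pass between left and right modules using the anti-involution $\iota$ that inverts the elements of $G$. Ranks are computed over an open uniform subgroup and divided by its index, and \emph{torsion} means of rank zero. If $M(p)$ is the $p$-primary submodule of a finitely generated $\Zp G$-module $M$, then
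\[ \mu(M)=\sum_{i\geqslant 0}\rk_{\Fp G}\,p^iM(p)/p^{i+1}M(p). \]
This is additive on torsion modules. For $R=\Zp G$ or $\Fp G$, a finitely generated module $M$ is \emph{pseudo-null over $R$} if $\Ext^i_R(M,R)=0$ for $i\leqslant1$.

Suppose that $G$ is pro-$p$ and $G/J$ is a uniform quotient. By \cite{AB2}, the kernels of the maps from $\Zp G$ and $\Fp G$ onto $\Fp(G/J)$ are localisable: their complements are Ore sets, and the localisations are local rings. For $G/J\cong\Zp$ see also \cite[Theorem 2.4]{CFKSV}.

From now on $F$ contains $k=\Q(\mu_p)$, and we fix an identification $\mu_p=\Fp$. A \emph{tower} is an admissible pro-$p$ extension $F_\infty/F$, and its \emph{layers} are its finite Galois subextensions $L/F$. All decomposition groups of finite primes in a tower are infinite. So the number of primes of $L$ above a given prime of $F$ is $o([L:F])$.

\subsection{Ranks and coinvariants}\label{coinv}

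\begin{lem} Let $G$ be a pro-$p$ $p$-adic Lie group, $N$ a closed normal subgroup, and $M$ a finitely generated $\Fp G$-module.
\begin{enumerate}
\item As $U$ shrinks through the open normal subgroups, $\dim M_U/[G:U]$ decreases to $\rk M$.
\item $\rk_{\Fp G}M\leqslant\rk_{\Fp(G/N)}M_N$.
\item If $M_N$ is pseudo-null over $\Fp(G/N)$, then $M$ is pseudo-null over $\Fp G$.
\item A finitely generated $\Zp G$-module $Y$ is pseudo-null if $Y/pY$ is pseudo-null over $\Fp G$.
\end{enumerate}
\end{lem}

\begin{proof} The ratio decreases by Nakayama's Lemma for finite $p$-groups. Its limit is the rank by Harris's estimate, proved over $\Fp$ in \cite[Theorem 2.1]{BLLS}. Comparing $U$ with $NU$ gives (2).

For (3), choose $U$ uniform with uniform image in $G/N$, and put $U_n=U^{p^n}$. Let $\fm$ be the maximal ideal of $\Fp U$ and $d=\dim G$. The canonical dimension $d(M)$ is the degree of growth of $\dim M/M\fm^n$ \cite[\S5]{AB1}. The kernel of $\Fp U\rightarrow\Fp[U/U_n]$ lies between $\fm^{dp^n}$ and $\fm^{p^n}$. Hence $M$ is pseudo-null exactly when $\dim M_{U_n}/[G:U_n]=O(p^{-2n})$. Now compare $U_n$ with $NU_n$. Part (4) follows from $d(Y)\leqslant d(Y/pY)+1$.
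\end{proof}

\subsection{Selmer data}\label{data}

Throughout, $S$ is a finite set of finite primes of $F$, containing those above $p$ and at least one other. Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$.

\begin{defn} A \emph{datum} is a finite $G_{F,S}$-module $V$ of $p$-power order, together with a $G_{F_v}$-submodule $V_v^+$ for each $v\in S$. It is \emph{relaxed} if $V_v^+=V$ for all $v\nmid p$. Writing $\ell$ for length over $\Zp$, we put
\[ \chi(V)=\sum_{v\mid p}[F_v:\Qp]\bigl(\ell(V_v^+)-\tfrac12\ell(V)\bigr). \]
\end{defn}

Submodules and quotients of $V$ become data by taking intersections and images of the $V_v^+$. Data can be restricted and induced along finite extensions, and a relaxed datum is regarded as a relaxed datum for every larger $S$. The dual datum is $V^*=\Hom(V,\mu_{p^\infty})$ with the annihilators of the $V_v^+$. It has $\chi(V^*)=-\chi(V)$.

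Let $H^i_S(F,V)$ be the cohomology of the mapping fibre of
\[ C^\bullet(G_{F,S},V)\longrightarrow\bigoplus_{v\in S}C^\bullet(F_v,V/V_v^+). \]
So a $1$-cocycle is a $1$-cocycle on $G_{F,S}$ together with, for each $v\in S$, an element of $V/V_v^+$ whose coboundary is its local image. We use two standard facts. First, Tate's formulae \cite{NSW} give
\[ \sum_i(-1)^{i+1}\ell(H_S^i(F,V))=\chi(V). \]
Second, by Poitou--Tate duality in the form \cite[Theorem 6.3.4]{Nek}, the finite groups $H^i_S(F,V)$ and $H_S^{3-i}(F,V^*)$ are naturally dual. If $V_v^+=V$, then the maps $H^0(F_v,V^*)\rightarrow H^1_S(F,V^*)$ and $H^2_S(F,V)\rightarrow H^2(F_v,V)$ are adjoint, up to a sign independent of $v$.

If $V$ is relaxed then $H^0_S(F,V^*)=0$, and so $H^3_S(F,V)=0$. Thus $H^2_S$ is right exact on relaxed data.

\subsection{Cohomology in a tower}\label{towers}

Let $F_\infty/F$ be a tower unramified outside $S$, with group $G$, and put $\Omega=\Fp G$. For a datum $V$ killed by $p$, Shapiro's Lemma gives
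\[ \HH^i_S(F_\infty,V):=\varprojlim_L H^i_S(L,V)=H^i_S(F,V\otimes\Omega). \]
Here $G_{F,S}$ acts diagonally on the left of $V\otimes\Omega$, and $\Omega$ acts on the right. There is a $G_{F,S}$-invariant pairing
\[ (V^*\otimes\Omega)\times(V\otimes\Omega)\rightarrow\Omega,\qquad \langle v^*\otimes\beta,v\otimes\alpha\rangle=v^*(v)\,\iota(\beta)\alpha. \]
We write $r(F_\infty,V)=\rk\HH^2_S(F_\infty,V)$.

\begin{lem}\hfill
\begin{enumerate}
\item There is a bounded complex of finitely generated free $\Omega$-modules whose $N$-coinvariants compute $\HH_S^\bullet(F_\infty^N,V)$, for every closed normal subgroup $N$.
\item $\rk\HH^1_S(F_\infty,V)=r(F_\infty,V)+\chi(V)$, and $\HH^i_S(F_\infty,V)$ is finite for $i\neq1,2$.
\item If $V$ is relaxed, then $r(F_\infty,V)$ does not depend on $S$,
\[ \HH^2_S(F_\infty,V)_N=\HH^2_S(F_\infty^N,V),\quad\mbox{and}\quad\HH^1_S(F_\infty,V^*)=\Hom_\Omega(\HH^2_S(F_\infty,V),\Omega). \]
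The last identification is compatible with passage to quotients of $G$.
\item Suppose that $\dim G\geqslant2$. Let $K/F$ be a finite Galois extension, unramified outside $S$, over which $V$ is trivial. Let $\cN\leqslant G_{F,S}$ be the subgroup fixing $KF_\infty$. Then restriction embeds $\HH^1_S(F_\infty,V)$ in $\Hom(\cN,V\otimes\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof} Part (1) is \cite[Proposition 1.6.5]{FK}, applied to the global and local groups. Applying Lemma \ref{coinv}(1) to the cokernels of the differentials shows that
\[ \rk\HH^i_S(F_\infty,V)=\lim_L\ \dim H^i_S(L,V)/[L:F]. \]
Since $H^0_S(L,V)$ and $H^3_S(L,V)$ have bounded order, (2) follows.

Enlarging $S$ changes $\dim H^1_S(L,V)$ by at most $\dim V$ for each new prime of $L$, so it does not change the ranks. The formula for coinvariants is right exactness. For a layer $L$ with group $\Delta$, duality now gives
\[ H^1_S(L,V^*)=\Hom_\Delta(H^2_S(L,V),\Fp\Delta)=\Hom_\Omega(\HH^2_S(F_\infty,V),\Fp\Delta), \]
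and (3) follows in the limit.

For (4), the groups $H^0(F_v,(V/V_v^+)\otimes\Omega)$ vanish because decomposition groups are infinite. So the kernel of restriction embeds in $H^1(\Gal(KF_\infty/F),V\otimes\Omega)$. Choose a uniform open normal subgroup $U$ of $\Gal(KF_\infty/F)$ fixing $K$. Then $V\otimes\Omega$ is free over $\Fp U$, and $U$ is a Poincar\'e duality group of dimension at least $2$. Hence $H^i(U,V\otimes\Omega)=0$ for $i\leqslant1$, and the kernel vanishes.
\end{proof}

\subsection{Adjoining $p$-power roots}\label{kummer}

Keep this notation, with $V$ relaxed. Let $b\in F^\times$ be an $S$-unit that has valuation one at some prime unramified in $F_\infty$. Put $F'_\infty=F_\infty(b^{1/p^\infty})$ and $\Omega'=\Fp\Gal(F'_\infty/F)$. The group $\Gal(F'_\infty/F_\infty)$ is isomorphic to $\Zp$; write a generator of it as $1+t$.

The Kummer character $\kappa_b\colon G_{F,S}\rightarrow\Fp$ defines an extension of the datum $V$ by itself. Let
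\[ \delta_b\colon\HH^1_S(F_\infty,V)\longrightarrow\HH^2_S(F_\infty,V) \]
be the connecting map, which is cup product with $\kappa_b$.

\begin{lem} If $M=\HH^2_S(F'_\infty,V)$, then $M/Mt\cong\HH^2_S(F_\infty,V)$ and $Mt/Mt^2\cong\coker\delta_b$. In particular $r(F'_\infty,V)\leqslant\rk\coker\delta_b$.
\end{lem}

\begin{proof} The map $g\mapsto\bar g(1+\kappa_b(g)\epsilon)$ identifies $\Omega'/\Omega't^2$ with $\Omega[\epsilon]/(\epsilon^2)$. By right exactness, the long exact sequence for $V\otimes\Omega[\epsilon]/(\epsilon^2)$ ends with
\[ \HH^1_S(F_\infty,V)\stackrel{\delta_b}{\longrightarrow}\HH^2_S(F_\infty,V)\rightarrow M/Mt^2\rightarrow M/Mt\rightarrow0. \]
For the last assertion, apply Lemma \ref{coinv}(2) to $Mt$, which has the same rank as $M$.
\end{proof}

\section{The Iwasawa algebra of the affine group}

\subsection{Centralisers}\label{centre}

For each integer $a>1$ we have $\Gal(k_a/\Q)\cong\Zp\rtimes\Zp^\times$. In this section
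\[ G=\Gal(k_a/k)=H\rtimes\Gamma,\qquad H\cong\Zp,\quad\Gamma=1+p\Zp, \]
and $D$ is the skew field of fractions of $\Omega=\Fp G$. We write ${}^sg=sgs^{-1}$. The subgroup $\mu_{p-1}$ of $\Zp^\times$ acts on $G$ in this way.

\begin{lem} Let $\alpha\in D^\times$ and $s\in\mu_{p-1}$. If $\alpha g={}^sg\,\alpha$ for all $g$ in an open subgroup of $G$, then $s=1$ and $\alpha\in\Fp$.
\end{lem}

\begin{proof} Let $1+t$ generate $H$. Then $t\Omega=\Omega t$, and $\Omega/\Omega t=\Fp\Gamma$ is a domain. So the $t$-adic order extends to a discrete valuation on $D$. The field of fractions $Q\subset D$ of $\Fp\Gamma$ maps isomorphically onto the residue field. Hence each element of $D$ has a unique Laurent expansion $\sum c_it^i$ with $c_i\in Q$.

By hypothesis $\alpha$ commutes with some $1\neq\gamma\in\Gamma$. Conjugation by $\gamma$ acts on expansions as the $Q$-automorphism $t\mapsto(1+t)^\gamma-1$ of the commutative field $Q((t))$. This automorphism is continuous and has infinite order, while $Q((t))$ is finite over $Q((f))$ for every non-zero $f$ of positive order. So its fixed field is $Q$, and $\alpha\in Q$.

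After replacing $(\alpha,s)$ by $(\alpha^{-1},s^{-1})$ if necessary, we have $\alpha\in\Fp\Gamma$. Regard elements of $\Omega$ as measures on $G$, and let $Z\subset\Gamma$ be the support of $\alpha$. Take $1\neq h\in H$ close to $1$. Then $\alpha h$ has support $\{{}^\gamma h\cdot\gamma:\gamma\in Z\}$, and ${}^sh\,\alpha$ has support $\{{}^sh\cdot\gamma:\gamma\in Z\}$. So $\gamma=s$ in $\Zp^\times$ for every $\gamma\in Z$. Thus $s=1$ and $Z=\{1\}$.
\end{proof}

\subsection{Linear independence}\label{indep}

For $\theta=\sum\alpha_i\otimes\beta_i\in D\otimes_{\Fp}D$ and $x\in D$, put $\theta(x)=\sum\alpha_ix\beta_i$. The first half of the next proof is Artin's argument for independence of characters; compare \cite{Mar}.

\begin{lem} Let $U$ be an open subgroup of $G$, and let $\theta_s,\theta'_s\in D\otimes_{\Fp}D$ for $s\in\mu_{p-1}$. If
\[ \sum_s\theta_s({}^sg)+\sum_s\theta'_s({}^sg^{-1})=0\quad\mbox{for all }g\in U, \]
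then every $\theta_s$ and every $\theta'_s$ is zero.
\end{lem}

\begin{proof} Suppose first that all $\theta'_s$ vanish. Fix an $\Fp$-basis of $D$. We must show that the functions $g\mapsto{}^sg\,\beta$ on $U$, with $\beta$ in the basis, are left linearly independent over $D$. If not, take a shortest relation $\sum_i\alpha_i\,{}^{s_i}g\,\beta_i=0$, scaled so that $\alpha_1=1$. Substitute $ug$ for $g$, where $u\in U$, and subtract ${}^{s_1}u$ times the original relation. The result is shorter, so $\alpha_i\,{}^{s_i}u={}^{s_1}u\,\alpha_i$ for all $i$ and $u$. By Lemma \ref{centre}, $s_i=s_1$ and $\alpha_i\in\Fp$. Putting $g=1$ contradicts the independence of the $\beta_i$.

In general, let $f(g)$ be the first sum. Its translates $g\mapsto f(ug)$, for $u\in U$, span a finite-dimensional left $D$-space. The same therefore holds for the second sum. Write $\theta'_s=\sum_i\alpha_{s,i}\otimes\beta_{s,i}$, with the $\alpha_{s,i}$ independent over $\Fp$ for each $s$. Translating the second sum by $u$ replaces $\theta'_s$ by $\sum_i\alpha_{s,i}\otimes{}^su^{-1}\beta_{s,i}$. By the first paragraph, these tensors span a finite-dimensional left $D$-space. So they all lie in $D\otimes E$ for some finite subspace $E$ of $D$. Then ${}^su^{-1}\beta_{s,i}\in E$ for all $u$ in the infinite group $U$, which forces $\beta_{s,i}=0$. We are now in the first case.
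\end{proof}

\section{Characterisation of the data whose second cohomology becomes torsion}

In this section $V$ is a relaxed datum killed by $p$.

\subsection{Positive data}\label{positive}

\begin{defn} We say that $V$ is \emph{positive} if $\chi(V')\geqslant0$ for every quotient $V'$ of $V$.
\end{defn}

\begin{lem} If $V$ is positive over $F$, then $\Ind_F^kV$ is positive over $k$.
\end{lem}

\begin{proof} Let $L/F$ be finite and Galois. On the $G_L$-submodules $W$ of $V$ consider the function $f(W)=\chi(V/W)$, computed over $L$. It satisfies
\[ f(W+W')+f(W\cap W')\leqslant f(W)+f(W'), \]
since each function $\dim(W+V_w^+)$ does. So there is a unique largest submodule minimising $f$, and it is $G_F$-stable. On $G_F$-stable quotients, restriction multiplies $\chi$ by $[L:F]$. Hence $V$ is positive over $F$ if and only if it is positive over $L$.

Next, a direct sum $V_1\oplus V_2$ of positive data is positive. Indeed, any quotient $W$ is an extension of a quotient $W_2$ of $V_2$ by a quotient $W_1$ of $V_1$, and $\dim W_v^+\geqslant\dim W_{1,v}^++\dim W_{2,v}^+$. Over the Galois closure of $F/k$, the induced datum is a direct sum of conjugates of $V$, and the lemma follows.
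\end{proof}

\subsection{Primes that lower the rank}\label{lower}

\begin{prop} Let $F_\infty/F$ be a tower with uniform Galois group, unramified outside $S$. Let $z\in\HH^1_S(F_\infty,V)$ and $y\in\HH^1_S(F_\infty,V^*)$ have images $\bar z$ and $\bar y$ over $F$. Let $q$ be a rational prime that lies below no prime of $S$ and splits completely in $F(V)$. For each prime $\fq\mid q$ of $F$ let $\phi_\fq\in G_{F,S}$ be a Frobenius element. If
\[ \sum_{\fq\mid q}\langle\bar y(\phi_\fq),\bar z(\phi_\fq)\rangle\neq0\quad\mbox{in }\Fp, \]
then $r(F_\infty(q^{1/p^\infty}),V)<r(F_\infty,V)$.
\end{prop}

\begin{proof} Let $S'$ consist of $S$ and the primes above $q$. By Lemmas \ref{kummer} and \ref{towers}(3), it is enough to show that $\delta_qz\in\HH^2_{S'}(F_\infty,V)$ is not a torsion element. For this it is enough to find $y'\in\HH^1_{S'}(F_\infty,V^*)$ whose pairing $(y',\delta_qz)\in\Omega$ is non-zero.

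The local submodule of $V^*$ at each $\fq$ is zero. So a cocycle $x$ for $S$, together with elements $w_\fq$ satisfying $x(\phi_\fq)=(\phi_\fq-1)w_\fq$, gives a cocycle for $S'$. We denote it by $[x;w_\fq]$. Fix a cocycle representing $y$.

Let $\Gamma=\Gal(F^{\cyc}/F)$, and let a subscript $c$ denote images under $\Omega\rightarrow\Fp\Gamma$. The cyclotomic character takes the value $q$ on every $\phi_\fq$. So all the elements $\phi_\fq-1$ have the same non-zero image $u\in\Fp\Gamma$. Also $\phi_\fq$ acts trivially on $V^*$. The Ore condition of (\ref{notation}) therefore provides $\omega\in\Omega$ with $\omega_c\neq0$, and $w_\fq\in V^*\otimes\Omega$, such that
\[ y(\phi_\fq)\,\omega=(\phi_\fq-1)w_\fq\quad\mbox{for all }\fq\mid q. \]
Define cocycles over $F_\infty$ and $F^{\cyc}$ respectively by
\[ y'=[y\omega;w_\fq],\qquad y''=[y_cu;y_c(\phi_\fq)]. \]
Since $\Fp\Gamma$ is commutative, $y'_cu=y''\omega_c$.

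The augmentation of $u$ is zero, so the image of $y''$ over $F$ is $[0;\bar y(\phi_\fq)]$. This class comes from $\bigoplus_\fq H^0(F_\fq,V^*)$. By the adjointness in (\ref{data}), its pairing with $\delta_q\bar z$ is
\[ \pm\sum_{\fq\mid q}\mathrm{inv}_\fq\bigl(\kappa_q\cup\langle\bar y(\phi_\fq),\bar z\rangle\bigr)=\pm\sum_{\fq\mid q}\langle\bar y(\phi_\fq),\bar z(\phi_\fq)\rangle. \]
The equality is local class field theory: $q$ is a uniformiser at $\fq$, and the character $\langle\bar y(\phi_\fq),\bar z\rangle$ of $G_{F_\fq}$ is unramified.

Thus $(y'',\delta_qz_c)\neq0$. As $\Fp\Gamma$ is a domain, $(y'_c,\delta_qz_c)\neq0$. This is the image of $(y',\delta_qz)$, which is therefore non-zero too.
\end{proof}

\subsection{Existence of such primes}\label{exist}

\begin{prop} Suppose that $V$ is defined over $k$ and $\chi(V)\geqslant0$. Suppose that $r(k_a,V)>0$, and that $r(k_a,V')=0$ for every proper quotient $V'$ of $V$. Then $r(k_a(q^{1/p^\infty}),V)<r(k_a,V)$ for some prime $q\nmid ap$.
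\end{prop}

\begin{proof} Take $S$ to be stable under $\Gal(k/\Q)$ and to contain the divisors of $a$. Let $\mathcal{G}$ be the Galois group over $\Q$ of the maximal extension of $k$ unramified outside $S$. Let $K$ be the Galois closure of $k(V)$ over $\Q$, and let $\cN$ be the normal subgroup of $\mathcal{G}$ fixing $Kk_a$.

By Lemma \ref{towers} there are non-zero classes $z\in\HH^1_S(k_a,V)$ and $y\in\HH^1_S(k_a,V^*)$. They restrict to non-zero $G_{k,S}$-equivariant homomorphisms
\[ z\colon\cN\rightarrow V\otimes\Omega,\qquad y\colon\cN\rightarrow V^*\otimes\Omega. \]

\emph{Step 1.} Consider the submodule
\[ W=\{v\in V:\langle y(\sigma),v\otimes1\rangle=0\mbox{ for all }\sigma\in\cN\}. \]
By Lemma \ref{towers}(4), $y$ has image zero in $\HH^1_S(k_a,W^*)$. So $y$ comes from
\[ \HH^1_S(k_a,(V/W)^*)=\Hom_\Omega(\HH^2_S(k_a,V/W),\Omega). \]
This group vanishes if $V/W$ is a proper quotient. Hence $W=0$.

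Choose $\tau\in\cN$ with $z(\tau)\neq0$. Write $z(\tau)=\sum v_i\otimes\alpha_i$, with $v_1\neq0$ and the $\alpha_i$ independent over $\Fp$. Choose $\sigma\in\cN$ with $\langle y(\sigma),v_1\otimes1\rangle\neq0$. Then
\[ \theta=\sum_i\langle y(\sigma),v_i\otimes1\rangle\otimes\alpha_i \]
is a non-zero element of $\Omega\otimes_{\Fp}\Omega$. For $g\in\mathcal{G}$ fixing $K$ we have $\langle y(\sigma),gz(\tau)\rangle=\theta(g)$.

\emph{Step 2.} Lift each $s\in\mu_{p-1}\subset\Gal(k_a/\Q)$ to $\mathcal{G}$, lifting $1$ to $1$. For $\rho\in\cN$ put
\[ B(\rho)=\sum_s\langle y({}^s\rho),z({}^s\rho)\rangle\in\Omega. \]
We claim that $B$ is not identically zero. For $g\in\mathcal{G}$ fixing $K$,
\[ B(\sigma\cdot{}^g\tau)-B(\sigma)-B({}^g\tau)=\sum_s\langle y({}^s\sigma),{}^sg\,z({}^s\tau)\rangle+\sum_s\langle{}^sg\,y({}^s\tau),z({}^s\sigma)\rangle. \]
The images of these $g$ form an open subgroup of $\Gal(k_a/k)$, and each ${}^sg$ acts trivially on $V$ and $V^*$. So the right-hand side has the form considered in Lemma \ref{indep}, with $\theta_1=\theta\neq0$. It cannot vanish for all $g$, which proves the claim.

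\emph{Step 3.} Fix $\rho$ with $B(\rho)\neq0$. Choose a layer $L$ of $k_a/k$, Galois over $\Q$, such that $B(\rho)$ has non-zero image in $\Fp\Delta$, where $\Delta=\Gal(L/k)$. Multiplying $z$ on the right by a group element does the same to $B(\rho)$. So we may assume that the coefficient of $1$ in this image is non-zero.

Let $\bar z$ and $\bar y$ be the images of $z$ and $y$ over $L$. For $\nu\in\cN$, write the image of $z(\nu)$ in $V\otimes\Fp\Delta$ as $\sum_gz(\nu)_g\otimes g$. Shapiro's isomorphism gives $\bar z(\nu)=z(\nu)_1$. By equivariance, $\bar z(g^{-1}\nu g)=g^{-1}z(\nu)_g$ for $g\in G_{k,S}$. The same holds for $y$. Our non-zero coefficient is therefore
\[ \sum_x\langle\bar y({}^x\rho),\bar z({}^x\rho)\rangle, \]
where $x$ runs over representatives in $\mathcal{G}$ of $\Gal(L/\Q)$.

By Chebotarev's theorem there are primes $q$, prime to $S$, with a Frobenius element in $\mathcal{G}$ as close to $\rho$ as we please. Such a prime splits completely in $KL$. The primes of $L$ above it have Frobenius elements close to the ${}^x\rho$. Since $\bar y$ and $\bar z$ are locally constant, Proposition \ref{lower} applies to the tower $k_a/L$. Changing the base from $L$ to $k$ divides both ranks by $[L:k]$.
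\end{proof}

\subsection{The characterisation}\label{main}

\begin{thm} The following are equivalent for a relaxed datum $V$ over $F$ that is killed by $p$:
\begin{enumerate}
\item $V$ is positive;
\item there is an integer $a>1$ such that $r(F_\infty,V)=0$ for every tower $F_\infty/F$ containing $F_a$;
\item $r(F_\infty,V)=0$ for some tower $F_\infty/F$.
\end{enumerate}
\end{thm}

\begin{proof} Clearly (2) implies (3). If (3) holds and $V'$ is a quotient of $V$, then $r(F_\infty,V')=0$ by right exactness. So $\chi(V')\geqslant0$ by Lemma \ref{towers}(2), which gives (1).

Assume (1). By Lemmas \ref{coinv}(2) and \ref{towers}(3), it suffices to find $a$ with $r(F_a,V)=0$. By Shapiro's Lemma, $\HH^2_S(k_a,\Ind_F^kV)$ is induced from $\HH^2_S(F_a,V)$. So Lemma \ref{positive} allows us to assume that $F=k$.

We first show that, for any relaxed datum $V'$ killed by $p$ and any prime $q\nmid ap$,
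\begin{equation}\label{special} r(k_{aq^n},V')\leqslant r(k_a(q^{1/p^\infty}),V')\quad\mbox{for all but finitely many }n\geqslant1. \end{equation}
The Galois group of $k_a(q^{1/p^\infty})/k$ is $G'=H'\rtimes\Gamma$ with $H'\cong\Zp^2$. The fields $k_{aq^n}$ are the fixed fields of distinct rank one direct summands $N_n$ of $H'$. The augmentation ideals of the $N_n$ generate distinct height one primes of the factorial ring $\Fp H'$. Every element of $\Fp G'$ is a power series in $\gamma-1$ with coefficients in $\Fp H'$, where $\gamma$ generates $\Gamma$. So a non-zero element has non-zero image in $\Fp(G'/N_n)$ for all but finitely many $n$. Now $\HH^2_S(k_a(q^{1/p^\infty}),V')$ has a free submodule with torsion quotient. Apply the last observation to non-zero elements that kill a finite set of generators of this quotient. We find that its $N_n$-coinvariants are torsion for almost all $n$, and (\ref{special}) follows.

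Now choose $a>1$ to minimise the non-negative integer $\sum_{V'}r(k_a,V')$, where $V'$ runs over the finitely many quotients of $V$. Suppose that the minimum is not zero, and take a quotient $V'$ of least dimension with $r(k_a,V')>0$. Since $V$ is positive, Proposition \ref{exist} applies to $V'$ and gives a prime $q$. Passing to $k_a(q^{1/p^\infty})$ lowers the term for $V'$, and raises no other term by Lemma \ref{coinv}(2). By (\ref{special}), some $aq^n$ gives a smaller sum than $a$. This contradiction shows that $r(k_a,V)=0$.
\end{proof}

\section{Selmer groups of abelian varieties}

\subsection{Heights and positivity}\label{heights}

Let $A/F$ be an abelian variety with good reduction outside $S$. For $v\mid p$, let $A_v^+\subset A[p^\infty]$ be the torsion of the formal group over an extension where $A$ is semistable. It is a divisible $G_{F_v}$-submodule of corank $c_v$, and an isogeny $A\rightarrow B$ maps $A_v^+$ onto $B_v^+$. Every finite Galois submodule $W$ of $A[p^\infty]$ is then a relaxed datum, with $W_v^+=W\cap A_v^+$ for $v\mid p$.

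\begin{lem}\hfill
\begin{enumerate}
\item $[F:\Q]\,(h(A)-h(A/W))\leqslant\chi(W)\log p$, with equality if $A$ is ordinary.
\item If $h(A)=h_{\min}(A)$, then $A[p]$ is positive.
\end{enumerate}
\end{lem}

\begin{proof} Both sides of (1) are multiplied by the degree under a finite extension, so we may assume that $A$ is semistable. Let $\mathcal{W}$ be the kernel of the isogeny on connected N\'eron models, and $\omega_{\mathcal{W}}$ its cotangent module at the identity. Faltings's formula \cite[Lemma 5]{Fal} reads
\[ [F:\Q]\,(h(A)-h(A/W))=\log|\omega_{\mathcal{W}}|-\tfrac12[F:\Q]\log|W|. \]
The module $\omega_{\mathcal{W}}$ is supported above $p$. Its $v$-component is the cotangent module of the kernel of the isogeny of formal groups, which is finite flat of order $|W_v^+|$. This component has order at most $|W_v^+|^{[F_v:\Qp]}$, with equality if that kernel is of multiplicative type (see \cite{Far}). This proves (1).

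A quotient datum $V'=A[p]/W$ is the kernel of the isogeny $A/W\rightarrow A/A[p]\cong A$. Its two structures as a datum agree, because $(A_v^++W)\cap A[p]=A_v^+[p]+W$. So (1) gives
\[ \chi(V')\log p\geqslant[F:\Q]\,(h(A/W)-h(A))\geqslant0. \qedhere \]
\end{proof}

\subsection{Proof of Theorem A}

The $F$-isogeny class of $A$ is finite \cite{Fal}. So there is an isogeny $B\rightarrow A$, with kernel $W$ of $p$-power order, such that $h(B)=h_{\min}(A)$. The datum $V=B[p]$ is positive by Lemma \ref{heights}. Take $a$ as in Theorem \ref{main}. Let $F_\infty$ be any tower containing $F_a$, and enlarge $S$ so that $F_\infty/F$ is unramified outside it.

For a datum $Z$, or a direct limit of data, put $\cH^i(Z)=\varinjlim_LH^i_S(L,Z)$. If $pZ=0$, then its Pontryagin dual $\cH^i(Z)^\vee$ is $\HH_S^{3-i}(F_\infty,Z^*)$. Put $Y_A=\cH^1(A[p^\infty])^\vee$, a finitely generated $\Zp G$-module.

We compare $Y_A$ with $X(A/F_\infty)$. At a prime $w$ above $v\mid p$, the field $F_{\infty,w}$ is deeply ramified. By Coates and Greenberg \cite[Proposition 4.3]{CG}, the Kummer condition there is the image of $H^1(F_{\infty,w},A_v^+)$. At the other primes it is zero. So the Selmer group is a subquotient of $\cH^1(A[p^\infty])$, and the two differ only by local $H^0$ terms above $p$ and local $H^1$ terms away from $p$. The duals of these local terms are induced from finitely generated $\Zp$-modules over infinite decomposition groups. They therefore have rank zero and $\mu$-invariant zero. Thus $X(A/F_\infty)$ is a subquotient of $Y_A$ with the same rank and $\mu$-invariant.

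(1) By Lemma \ref{towers}(3) and the choice of $a$, we have $\cH^2(V)^\vee=\HH^1_S(F_\infty,V^*)=0$. The long exact sequence for multiplication by $p$ then shows that $\cH^2(B[p^\infty])=0$ and that $Y_B$ has no $p$-torsion. It also embeds $Y_B/pY_B$ in $\HH^2_S(F_\infty,V^*)$ with finite cokernel. By Lemma \ref{towers}(2),
\[ \rk Y_B=\rk\HH^2_S(F_\infty,V^*)=-\chi(V^*)=\sum_{v\mid p}[F_v:\Qp](c_v-\dim A). \]
The isogeny identifies $Y_A[1/p]$ with $Y_B[1/p]$, so $Y_A$ has the same rank.

(2) Now $Y_A$ and $Y_B$ are torsion, and $\mu(Y_B)=0$. There is an exact sequence
\[ \cH^0(A[p^\infty])\rightarrow\cH^1(W)\rightarrow\cH^1(B[p^\infty])\rightarrow\cH^1(A[p^\infty])\rightarrow\cH^2(W)\rightarrow0, \]
whose first term is cofinitely generated over $\Zp$. Hence
\[ \mu(Y_A)=\mu(\cH^2(W)^\vee)-\mu(\cH^1(W)^\vee)=-\chi(W). \]
The last equality is Lemma \ref{towers}(2) for $W^*$ when $pW=0$, and follows in general by additivity. Now apply Lemma \ref{heights}(1) to $B\rightarrow A$.

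(3) Here $\chi(V)=0$, so all the groups $\HH^i_S(F_a,V^*)$ are torsion. Localise the free complex of Lemma \ref{towers}(1) for $V^*$ at the kernel of $\Fp G\rightarrow\Fp\Gal(F_a/F)$. We obtain a bounded free complex over a local ring which is exact over the residue skew field, and so is exact. Thus $Y_B/pY_B$ is $\cS_a$-torsion. By Nakayama's Lemma over $(\Zp G)_{\cS_a}$, so is $Y_B$. Hence $Y_A$ and its subquotient $X(A/F_\infty)$ are $\cS_a^*$-torsion. \qed

\section{Pseudo-nullity of class groups and fine Selmer groups}

\subsection{Multiplicity in codimension one}\label{mult}

Let $G$ be uniform of dimension $d\geqslant2$, and let $\fm$ be the maximal ideal of $\Omega=\Fp G$. Then $R=\gr\Omega$ is a polynomial ring in $d$ variables over $\Fp$. For a finitely generated module $M$ put
\[ e(M)=\lim_{n\rightarrow\infty}(d-1)!\,n^{1-d}\dim M/M\fm^n. \]
This is finite exactly when $M$ is torsion. On torsion modules it is additive and integer-valued, and it vanishes exactly on the pseudo-null ones. It can be computed from the graded module of any good filtration.

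\begin{lem}\hfill
\begin{enumerate}
\item Suppose that $G=G'/N$, where $G'$ is uniform and $N\cong\Zp$ is generated by $1+t$. Then $e(M)\leqslant e(M/Mt)$ for every finitely generated $\Fp G'$-module $M$, the two sides being computed over $G'$ and $G$ respectively.
\item Given finitely generated $\Omega$-modules $M_1$ and $M_2$, there is an integer $n$ with the following property. If $I\subset\fm^n$ is an ideal and $M$ is a finitely generated module with an exact sequence
\[ M_1\rightarrow M/MI\rightarrow M_2/M_2I\rightarrow0, \]
then $e(M)\leqslant e(M_1)+e(M_2)$.
\end{enumerate}
\end{lem}

\begin{proof} (1) Let $\mathfrak{n}$ be the maximal ideal of $\Fp G'$. Filtering $M$ by the submodules $Mt^i$ gives
\[ \dim M/M\mathfrak{n}^n\leqslant\sum_{i<n}\dim M/(Mt+M\mathfrak{n}^{n-i}), \]
and the claim follows.

(2) Write $M_i=P_i/K_i$ with $P_i$ free of finite rank. Choose finitely many elements of $K_i$ whose $\fm$-adic symbols generate $\gr K_i$. Let $w$ exceed the degrees of all these symbols, and put $n=2w$.

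Lifting generators gives a surjection $P_1\oplus P_2\rightarrow M$. Modulo $(P_1\oplus P_2)I$, its kernel contains $(x,0)$ for each chosen $x\in K_1$, and an element $(*,x')$ for each chosen $x'\in K_2$. Filter $P_1\oplus P_2$ by placing the basis of $P_1$ in degree $w$ and that of $P_2$ in degree $0$. These elements of the kernel then have symbols $(\gr x,0)$ and $(0,\gr x')$. So $\gr M$ is a quotient of $\gr M_1\oplus\gr M_2$, up to a shift.
\end{proof}

\subsection{Elements that are unimodular in codimension one}\label{unimod}

The following is a filtered version of a familiar argument of Bourbaki.

\begin{lem} Let $\cX$ be a finitely generated left $\Omega$-module of rank at least $2$, and put $\cX^*=\Hom_\Omega(\cX,\Omega)$. For $\sigma\in\cX$, let $\mathfrak{a}_\sigma$ be the right ideal $\{z(\sigma):z\in\cX^*\}$. Then $\Omega/\mathfrak{a}_\sigma$ is pseudo-null for all $\sigma$ in some non-empty open subset of $\cX$.
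\end{lem}

\begin{proof} We may factor out the torsion submodule and embed $\cX$ in a free module. For the induced filtration, $P=\gr\cX$ is a torsion-free $R$-module of rank at least $2$. For each irreducible $\pi\in R$, the localisation $P_{(\pi)}$ is free. Say that $x\in P$ \emph{vanishes at $\pi$} if $x\in\pi P_{(\pi)}$.

We first find a homogeneous element that vanishes at no $\pi$. There are at least two non-associate irreducible forms in each large degree. Multiplying by such forms lets us equalise degrees without affecting any given finite set of $\pi$.

Take a homogeneous $x_1\neq0$. It vanishes at finitely many $\pi$, all homogeneous. By prime avoidance there is a homogeneous $x_2$, independent of $x_1$, which vanishes at none of them. The elements $x_1,x_2$ become dependent in $P_{(\pi)}/\pi P_{(\pi)}$ for only a finite set $\Pi$ of homogeneous $\pi$. Let $f$ be the product of those $\pi\in\Pi$ at which $x_1$ does not vanish. Choose non-associate irreducible forms $f_1,f_2$ outside $\Pi$ such that
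\[ x=f_1x_1+f_2fx_2 \]
is homogeneous. At each $\pi\in\Pi$ exactly one of the two summands vanishes. At any other $\pi$, vanishing of $x$ would require $\pi$ to divide both $f_1$ and $f_2f$. So $x$ vanishes nowhere.

The spectral sequence for $\Ext$ of a filtered module \cite{Bj} embeds $\gr(\cX^*)$ in $\Hom_R(P,R)$. The quotient has a finite filtration by subquotients of $\Ext^1_R(P,R)$, so it is zero at each prime of height one. Hence the values of $\gr(\cX^*)$ on $x$ form an ideal of $R$ contained in no prime of height one. This ideal lies in $\gr\mathfrak{a}_\sigma$ whenever $\sigma$ has symbol $x$, and such $\sigma$ form an open set.
\end{proof}

\subsection{Primes that lower the multiplicity}\label{descent}

Suppose that $F\neq\Q(\mu_3)$, so that $[F:\Q]\geqslant4$, and that the ring of $S$-integers of $F$ is principal. Let $K_S$ be obtained from $F$ by adjoining all $p$-power roots of all $S$-units. Its Galois group is an extension of $\Zp$ by a free $\Zp$-module of rank at least $2$, on which $\Zp$ acts by scalars congruent to $1$ modulo $p$. So it is uniform of dimension at least $3$. Each $v\in S$ has an $S$-unit as uniformiser, so its decomposition group has dimension at least $2$.

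Regard $\mu_p$ as a datum with $V_v^+=V$ for all $v$. For each layer $L$ of a tower unramified outside $S$, Kummer theory and class field theory give an exact sequence
\begin{equation}\label{brauer} 0\rightarrow\Cl_S(L)/p\rightarrow H^2_S(L,\mu_p)\rightarrow\bigoplus_{w\mid S}\Fp\rightarrow\Fp\rightarrow0, \end{equation}
where $\Cl_S(L)$ is the $S$-class group \cite{NSW}. Put $M_S=\HH^2_S(K_S,\mu_p)$. It contains $Y=\varprojlim\Cl_S(L)/p$, and $M_S/Y$ is pseudo-null because of the size of the decomposition groups.

\begin{prop} If $0<e(M_S)<\infty$, then $e(M_{S\cup\{\fq\}})<e(M_S)$ for some prime $\fq\notin S$ of $F$.
\end{prop}

\begin{proof} Let $G=\Gal(K_S/F)$. Let $\cX$ be the maximal elementary abelian $p$-quotient of the kernel of $G_{F,S}\rightarrow G$. It is a finitely generated $\Omega$-module that maps onto $Y$. Since $H^i(G,\Omega)=0$ for $i\leqslant2$, restriction identifies $\HH^1_S(K_S,\mu_p)$ with $\cX^*$. By Lemma \ref{towers}(2), $\cX$ has rank $[F:\Q]/2\geqslant2$.

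The open set in Lemma \ref{unimod} generates a submodule of finite index in $\cX$, and $Y$ is not pseudo-null. So that set contains an element $\sigma$ whose image generates a submodule $Y_\sigma$ of $Y$ that is not pseudo-null. Put $M_1=M_S/Y_\sigma$ and $M_2=\Omega/\mathfrak{a}_\sigma$. Then
\[ e(M_1)+e(M_2)<e(M_S). \]
Take $n$ as in Lemma \ref{mult}(2). Take a layer $L$, with group $\Delta$, such that $I=\ker(\Omega\rightarrow\Fp\Delta)$ lies in $\fm^n$. Let $L'$ be the maximal elementary abelian $p$-extension of $L$ unramified outside $S$. Choose $\fq\notin S$ with a Frobenius element in $\Gal(L'/F)$ equal to the image of $\sigma$. In particular $\fq$ splits completely in $L$. Put $S'=S\cup\{\fq\}$, and let $b$ generate $\fq$ in the ring of $S$-integers. Then $K_{S'}=K_S(b^{1/p^\infty})$.

Comparing (\ref{brauer}) for $S$ and $S'$ gives an exact sequence
\[ H^2_S(L,\mu_p)\rightarrow H^2_{S'}(L,\mu_p)\rightarrow\Fp\Delta\rightarrow0. \]
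The first map kills the classes of the primes above $\fq$, and these span the image of $Y_\sigma$. The second map records the local invariants at those primes. For $z\in\HH^1_S(K_S,\mu_p)=\cX^*$, it sends the image of $\delta_bz$ to $\pm z(\sigma)$ modulo $I$, by the local calculation in (\ref{lower}). Set
\[ C=\HH^2_{S'}(K_S,\mu_p)/\delta_b\HH^1_S(K_S,\mu_p). \]
By Lemma \ref{towers}(3) we obtain an exact sequence $M_1\rightarrow C/CI\rightarrow M_2/M_2I\rightarrow0$. Hence $e(C)<e(M_S)$.

Finally apply Lemma \ref{kummer} to $M=M_{S'}$. The module $M/Mt$ is torsion over $\Omega$, so it is pseudo-null over $\Fp\Gal(K_{S'}/F)$. The module $Mt/Mt^2$ is a quotient of $C$. By Lemma \ref{mult}(1),
\[ e(M_{S'})=e(Mt)\leqslant e(C)<e(M_S). \qedhere \]
\end{proof}

\subsection{Proof of Theorem B}

The datum $\mu_p$ is positive, so Theorem \ref{main} supplies an integer $a$ for it. Enlarge the given set of primes to a set $S$ as in (\ref{descent}) for which $a$ is an $S$-unit. Then $K_S\supset F_a$, so $e(M_S)$ is finite. After applying Proposition \ref{descent} finitely many times we have $e(M_S)=0$.

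Let $F_\infty$ be as in the theorem. By Lemmas \ref{coinv}(3) and \ref{towers}(3), the module $\HH^2_S(F_\infty,\mu_p)$ is pseudo-null over $\Fp G$.

(1) Let $X_S$ be the inverse limit of the $p$-parts of the $S$-class groups of the layers. By (\ref{brauer}), $X_S/pX_S$ embeds in $\HH^2_S(F_\infty,\mu_p)$. So $X_S$ is pseudo-null by Lemma \ref{coinv}(4). The kernel of $X_{\mathrm{nr}}(F_\infty)\rightarrow X_S$ is a quotient of $\bigoplus_{v\in S}\Zp G\otimes_{\Zp G_v}\Zp$, where $G_v$ is a decomposition group. This is pseudo-null since $\dim G_v\geqslant2$.

(2) Let $T$ be the Tate module of the dual abelian variety. By Poitou--Tate duality, the dual fine Selmer group embeds in $Z=\varprojlim H^2(G_{L,S},T)$; see \cite{CS}. Every composition factor of $T/pT$ is isomorphic to $\mu_p$. By right exactness, $Z/pZ$ has a finite filtration by quotients of $\HH^2_S(F_\infty,\mu_p)$. So $Z$ is pseudo-null by Lemma \ref{coinv}(4). \qed

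\begin{rmks}\hfill
\begin{enumerate}
\item Infinitely many fields $F_a$ work in Theorem A. By (\ref{special}), we may replace $a$ by $aq^n$ for any prime $q\nmid ap$ and all large $n$. The proof does not produce an explicit value of $a$.
\item The inequalities of Lemma \ref{coinv} go in one direction only. So the Conjecture for $F^{\cyc}$, and for $F(A[p^\infty])$ itself, does not follow from our results.
\item Wadsley \cite{Wad} asks for Ore sets inside the complement of the kernel of $\Zp G\rightarrow\Zp\Gal(F^{\cyc}/F)$, because these make Akashi series well-defined. The set $\cS_a^*$ contains the canonical Ore set of \cite{CFKSV}, but it meets that kernel. So the characteristic element given by Theorem A need not specialise to an Akashi series.
\end{enumerate}
\end{rmks}

\end{document}
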